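\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Local rigidity of solvable and hyperbolic group actions]{Local rigidity of solvable and hyperbolic group actions on quotients of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove smooth local rigidity for actions of small groups by translations on compact quotients of simple Lie groups. On the congruence quotients of $\SL_d(\bR)$, $d\ge14$, defined by division algebras, the result covers every $\bZ\ltimes_\lambda\bR$-action generated by a translation and an eigenflow with $|\lambda|\neq1$, every connected subgroup of exponential growth, and every Hitchin representation of a surface group. On arbitrary compact quotients it covers $\SL_2(\bR)$, its closed cocompact subgroups and the solvable Baumslag--Solitar groups, in all sufficiently large representations of $\SL_2(\bR)$. A large multiple of an Anosov representation of a torsion-free non-cyclic group gives a locally rigid action if and only if the group is one-ended.
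\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $G$ be a connected non-compact simple linear Lie group, $\Gamma$ a cocompact lattice and $M=G/\Gamma$. A homomorphism $\rho_0:\Lambda\to G$ gives an action $\alpha$ of $\Lambda$ on $M$ by left translations, and we ask whether all nearby smooth actions are again of this kind. Here $\Lambda$ is a Lie group, possibly discrete, with a compact generating set $S$. We call $\alpha$ \emph{locally rigid} if there is $r$ such that every $C^\infty$ action $\beta$ which is sufficiently $C^r$-close to $\alpha$ on $S$ is conjugate to an action by translations, through a $C^\infty$ diffeomorphism that is $C^1$-close to the identity. The new translations may differ from the old ones, since $\rho_0$ itself may be deformable. Two lines of work lead to this question.

The first is higher rank rigidity. For abelian groups of higher rank, local rigidity was proved by Katok and Spatzier \cite{KS97} for Anosov actions, by Damjanovi\'c and Katok \cite{DK10} and Vinhage and Wang \cite{VW19} for partially hyperbolic actions, and by Z.~J.~Wang \cite{Wan19} for many actions with little or no hyperbolicity. Fisher and Margulis \cite{FM09} proved it for affine actions of higher rank semisimple groups and their lattices. These proofs depend on commuting elements, or on superrigidity and property (T).

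The second asks how few relations are enough. Liu \cite{Liu19} showed that an irreducible toral automorphism $A$ and the linear flow along an eigenvector $v$ generate a locally rigid action of $\bZ\ltimes_\lambda\bR$, up to rescaling $v$. That proof begins by solving the cohomological equation over the flow, which is Diophantine. On $G/\Gamma$ the corresponding flow is unipotent, and its cohomological equation can have infinitely many obstructions. We show that the theorem nevertheless has an exact counterpart on $G/\Gamma$ when $M$ mixes fast enough, and that the same mechanism applies to groups which are far from solvable.

Let $\pi$ be a finite dimensional representation of $G$ and $\omega>0$. We say that $M$ is \emph{mixing of type $(\pi,\omega)$} if, for some $C$ and some integer $N\geq1$,
\begin{equation}\label{EqType}
\Big|\int_M f_1(g^{-1}x)f_2(x)\,dx\Big|\le C\|\pi(g)\|^{-\omega}|f_1|_N|f_2|_N
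\end{equation}
for all $g\in G$ and all smooth $f_1,f_2$ with $\int f_1=0$. Here $|\cdot|_N$ is the Sobolev norm of order $N$.

\begin{theorem}\label{ThmMain}
Suppose that $M$ is mixing of type $(\Ad,\omega)$ with $\omega>2$. This holds if $G=\SL_d(\bR)$, $d\ge14$, and $\Gamma$ is a congruence subgroup of $\SL_1(D)$, where $D$ is a central division algebra over $\mathbb Q$ of degree $d$ which splits over $\bR$. Then the following actions on $M$ are locally rigid:
\begin{enumerate}
\item the $\bZ\ltimes_\lambda\bR$-action generated by $A$ and $\exp(tv)$, for any $A\in G$ and any eigenvector $v$ of $\Ad A$ with real eigenvalue $\lambda\ne\pm1$;
\item the action of any connected Lie subgroup of $G$ of exponential growth.
\end{enumerate}
\end{theorem}

Part (2) includes every copy of the two dimensional group $ax+b$ or of $\SL_2(\bR)$, and every non-amenable connected subgroup. If the lattice is arbitrary, we ask instead that the representation be large.

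\begin{theorem}\label{ThmSL2}
Let $\Gamma$ be any cocompact lattice in $\SL_d(\bR)$. Let $\tau:\SL_2(\bR)\to\SL_d(\bR)$ have irreducible summands of dimensions $d_1\ge d_2\ge\cdots$, and suppose
\begin{equation}\label{EqLarge}
\sum_i\lfloor d_i^2/4\rfloor>2d_1 .
\end{equation}
Let $\Lambda<\SL_2(\bR)$ be a closed cocompact subgroup, or the Baumslag--Solitar group $BS(1,\lambda)=\langle x\mapsto\lambda x,\ x\mapsto x+1\rangle$ with the discrete topology, where $\lambda\geq 2$ is an integer. Then the action of $\Lambda$ on $\SL_d(\bR)/\Gamma$ through $\tau$ is locally rigid.

If moreover $\tau$ is irreducible and $\Lambda$ is $\bZ\ltimes_\lambda\bR$, $\lambda>1$, or $BS(1,\lambda)$, then every nearby action is smoothly conjugate to the original one.
\end{theorem}

Up to trivial summands, only finitely many $\tau$ violate \eqref{EqLarge}. For irreducible $\tau$ it says that $d\ge9$.

We turn to hyperbolic groups. Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values and $|\gamma|$ for word length. A linear representation $\rho_0$ of a hyperbolic group is \emph{$\kappa$-Anosov} if $(\sigma_{\kappa+1}/\sigma_\kappa)(\rho_0(\gamma))\le Ce^{-\mu|\gamma|}$ for some $C,\mu>0$, and \emph{Anosov} if this holds for some $\kappa$; see \cite{Lab06,BPS19}.

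\begin{theorem}\label{ThmEnds}
Let $\Lambda$ be a torsion-free non-cyclic hyperbolic group and $\rho_0:\Lambda\to\SL_n(\bR)$ an Anosov representation. For all large $j$ and every cocompact lattice $\Gamma<\SL_{nj}(\bR)$, the action of $\Lambda$ on $\SL_{nj}(\bR)/\Gamma$ through $\rho_0^{\oplus j}$ is locally rigid if and only if $\Lambda$ is one-ended.
\end{theorem}

\begin{theorem}\label{ThmHitchin}
Let $M=\SL_d(\bR)/\Gamma$ be as in Theorem \ref{ThmMain}. Every Hitchin representation of a closed surface group into $\SL_d(\bR)$ gives a locally rigid action on $M$.
\end{theorem}

The numerical thresholds are those given by the proof. We do not claim that they are sharp, and we do not decide the cases below them.

All four theorems follow from one criterion, Theorem \ref{ThmKAM}, which we prove by a KAM scheme. Over a single mixing element $a$, the linearized equation has two distributional solutions $u^+$ and $u^-$, obtained by summing forward and backward, and they are smooth in complementary directions. We compare them along a path in $\Lambda$ which joins $a^n$ to $a^{-n}$ far from the identity. Stopping at $n\asymp\log(1/\epsilon)$, where $\epsilon$ is the size of the perturbation, shows that they agree up to $\epsilon^{1+\theta}$. This is enough for convergence. The translations around which we linearize change at each step, and they need not satisfy the relations of $\Lambda$ until the limit.

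Several ingredients are borrowed. The two one-sided sums come from Katok and Spatzier \cite{KS94}, who identify them by means of a commuting element. Their use in a KAM scheme is due to \cite{DK10}. Deducing regularity from exponential mixing follows \cite{KS94,FKS13}, and Spatzier and Yang \cite{SY21} combine this with a KAM scheme for $\bZ^k$-actions on nilmanifolds. The model is adjusted at each step as in \cite{Liu19,Wan19}.

Other rigidity results for these groups are known. Ghys showed that volume preserving locally free actions of $ax+b$ on closed $3$-manifolds are homogeneous \cite{Ghy85}, and proved rigidity of Fuchsian actions on the circle \cite{Ghy93}. Asaoka constructed non-homogeneous actions of $ax+b$ on quotients of $\SL_2(\bR)$ \cite{Asa12}, and proved local rigidity for actions of parabolic subgroups of other rank one groups \cite{Asa15}. Burslem and Wilkinson \cite{BW04} treated solvable actions on the circle, and Wilkinson and Xue \cite{WX20} abelian-by-cyclic actions on tori. The bibliography of \cite{Wan19} also lists a manuscript on solvable partially hyperbolic actions, which we have not seen. The actions considered here preserve volume, have no Anosov element, and can have orbits of dimension at most two and arbitrarily large codimension.

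\section{Preliminaries}

Let $m=\dim M$, and fix an inner product on $\fg=\operatorname{Lie}G$ with orthonormal basis $Y_1,\dots,Y_m$. An element $Y\in\fg$ acts on functions by $Yf(x)=\frac d{dt}f(\exp(tY)x)|_{t=0}$, and this operator is skew-symmetric on $L^2(M)$. We write $\|\cdot\|_r$ for the $C^r$ norm and $|f|_l=\|(1-\sum Y_i^2)^{l/2}f\|_{L^2}$ for the norm of $H^l$, $l\in\bZ$. The notation $x\ll y$ means $x\le Cy$, where $C$ depends only on the unperturbed data and on any subscripts shown. Thus $|f|_r\ll_r\|f\|_r\ll_r|f|_{r+m}$.

For $T\ge1$, let $S_T$ be the spectral projection of $(1-\sum Y_i^2)^{1/2}$ onto $[1,T]$. For $l\le l'$,
\begin{equation}\label{EqSmooth}
|S_Tf|_{l'}\le T^{l'-l}|f|_l,\qquad |f-S_Tf|_l\le T^{l-l'}|f|_{l'} .
\end{equation}

We identify vector fields with maps $f:M\to\fg$. Push-forward by $g\in G$ is $(g\cdot f)(x)=\Ad(g)f(g^{-1}x)$. It commutes with the projection $f\mapsto f^0=f-\int f$, and
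\begin{equation}\label{EqComm}
Y(g\cdot f)=g\cdot\big((\Ad(g)^{-1}Y)f\big).
\end{equation}
From now on $M$ is mixing of type $(\pi,\omega)$. Then
\begin{equation}\label{EqMix}
|g\cdot f^0|_{-N}\ll\phi(g)|f|_N,\qquad\text{where }\ \phi(g)=\|\Ad g\|\,\|\pi(g)\|^{-\omega}.
\end{equation}

Put $E_f(x)=\exp(f(x))x$, so that $gE_fg^{-1}=E_{g\cdot f}$. Every map $C^0$-close to the identity is $E_f$ for a unique small $f$. For small continuous $f,f'$, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{EqBCH}
E_fE_{f'}=E_{f''},\qquad f''=f\circ E_{f'}+f'+O(\|f\|_0\|f'\|_0).
\end{equation}
If $\|f\|_1$ is small, then $E_f$ is a diffeomorphism with inverse $E_{-f\circ E_f^{-1}}$. These formulas and the tame estimates for composition and inversion \cite[\S II.2.3]{Ham82} give the following standard lemma.

\begin{lemma}\label{LemComp}
If $f_1,\dots,f_4$ are smooth and sufficiently $C^1$-small, then $E_{f_1}^{-1}E_{f_2}E_{f_3}E_{f_4}=E_f$, where
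$$\|f+f_1-f_2-f_3-f_4\|_0\ll\sum\|f_i\|_1^2,\qquad\|f\|_r\ll_r1+\sum\|f_i\|_r .$$
\end{lemma}

We need two mixing estimates for $G=\SL_d(\bR)$. Both are consequences of known results. For $1\le\kappa\le d/2$ let $\pi_\kappa=\wedge^\kappa\bR^d\otimes(\wedge^\kappa\bR^d)^*$. With $\sigma_i=\sigma_i(g)$, we have $\|\Ad g\|\asymp\sigma_1/\sigma_d$ and
\begin{equation}\label{EqPi}
\|\pi_\kappa(g)\|=\prod_{i\le\kappa}\frac{\sigma_i}{\sigma_{d+1-i}},\qquad
\frac{\sigma_2}{\sigma_1}(\pi_\kappa(g))=\max\Big(\frac{\sigma_{\kappa+1}}{\sigma_\kappa},\frac{\sigma_{d-\kappa+1}}{\sigma_{d-\kappa}}\Big).
\end{equation}

\begin{lemma}\label{LemMixing}
Let $M=\SL_d(\bR)/\Gamma$ with $d\ge3$.
\begin{enumerate}
\item $M$ is mixing of type $(\pi_\kappa,\omega)$ for all $\kappa\le d/2$ and $\omega<1/2$.
\item If $d\ge14$ and $\Gamma$ is a congruence subgroup of $\SL_1(D)$ as in Theorem \ref{ThmMain}, then $M$ is mixing of type $(\Ad,\omega)$ for all $\omega<(d-1)/6$.
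\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\mathrm{SO}(d)$. It suffices to bound the matrix coefficient of $K$-finite unit vectors $f_1,f_2$ of mean zero by $C(\dim\langle Kf_1\rangle\dim\langle Kf_2\rangle)^{1/2}\|\pi(g)\|^{-\omega}$. Summing over $K$-types then gives \eqref{EqType}, as in \cite[\S3]{KS94}. For (1), this bound is Oh's theorem \cite[Theorem 1.1]{Oh02}, applied to the strongly orthogonal roots $e_i-e_{d+1-i}$, $i\le\kappa$. It holds in every unitary representation without invariant vectors.

For (2), put
$$\Delta(g)=\prod_{i<d}(\sigma_i/\sigma_{i+1})^{i(d-i)/2}\ge(\sigma_1/\sigma_d)^{(d-1)/2}.$$
The Harish-Chandra function satisfies $\Xi\ll_\eta\Delta^{-1+\eta}$ for all $\eta>0$, and the density of Haar measure in Cartan coordinates is $O(\Delta^2)$. By \cite{CHH88}, if a unitary representation has a dense set of vectors with matrix coefficients in $L^6(G)$, then the bound above holds with $\Xi(g)^{1/3}$ in place of $C\|\pi(g)\|^{-\omega}$. So it is enough to check this integrability.

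We may shrink $\Gamma$ to $\SL_1(D)\cap K_f$, with $K_f$ compact and open in the finite adelic points of $D^\times$. Then $M$ is a connected component of $\bR_{>0}K_f\backslash D_{\mathbb A}^\times/D^\times$. Hence $L^2(M)$ embeds in a sum of archimedean components $\Pi$ of automorphic representations of $D^\times$. By the Jacquet--Langlands correspondence \cite{Bad08}, each $\Pi$ is also the archimedean component of a discrete automorphic representation of $\GL_d$. By \cite{MW89}, there are a factorization $d=kl$ and a unitary cuspidal representation $\chi$ of $\GL_k$ such that $\Pi$ is a quotient of the representation induced from
$$\chi_\infty|\det|^{(l-1)/2}\otimes\dots\otimes\chi_\infty|\det|^{-(l-1)/2}.$$
If $k=1$, then $\Pi$ is a character and contributes only constants. Let $k\ge2$. Being generic and unitary, $\chi_\infty$ is induced from a tempered representation twisted by real exponents in $(-\frac12,\frac12)$ with sum zero \cite{JS81,Vog86}. So $\Pi$ is a subquotient of a representation induced from a tempered one with exponents $\nu_1\ge\dots\ge\nu_d$, where
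$$\nu_1+\dots+\nu_i\le\frac1k\cdot\frac{i(d-i)}2+\frac{\min(i,d-i)}2\le\Big(\frac12+\frac2d\Big)\frac{i(d-i)}2 .$$
The first term accounts for the numbers $\frac{l-1}2,\dots,-\frac{l-1}2$, each repeated $k$ times. It is their exact contribution when $k\mid i$, and an upper bound otherwise by concavity. The second term accounts for the exponents of $\chi_\infty$. By \cite[Propositions 7.14 and 7.15]{Kna86}, each $K$-finite coefficient of $\Pi$ is
$$O\Big(\Xi\prod\sigma_i^{\nu_i}\Big)=O\big(\Xi\,\Delta^{1/2+2/d}\big).$$
This lies in $L^6(G)$, because $\frac12-\frac2d>\frac13$.
\end{proof}

We can now state the criterion. A \emph{word} is a finite string $w$ in the letters $s$ and $s^{-1}$, $s\in S$. Its length is $|w|$, and $w\equiv w'$ means that two words represent the same element of $\Lambda$. A \emph{model} is an arbitrary map $\rho:S\to G$, extended multiplicatively to words. A neighborhood of $\rho_0$ will mean the set of all models within a given uniform distance of $\rho_0|_S$.

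\begin{assumption}\label{AssuPath}
There are $a\in S$, a neighborhood $\cU$ of $\rho_0$ and $C_0,\delta>0$ such that every $\rho\in\cU$ satisfies:
\begin{enumerate}
\item $\phi(\rho(a)^j)\le C_0e^{-\delta|j|}$ for all $j\in\bZ$.
\item For every $n\ge C_0$ and $z\in\{a^{-n}\}\cup\{sa^n:s\in S\}$, there are words $w_0\equiv a^n,w_1,\dots,w_J\equiv z$ with $J\le e^{C_0n}$ and $|w_i|\le C_0n$, such that $w_{i+1}\equiv w_it_i$ for words $t_i$ of length at most $C_0$, and
$$\sum_{i<J}\phi(\rho(w_i))\le C_0e^{-\delta n}.$$
\end{enumerate}
\end{assumption}

\begin{theorem}\label{ThmKAM}
Under Assumption \ref{AssuPath}, $\alpha$ is locally rigid. The limiting action by translations is given on $S$ by a model in $\cU$.
\end{theorem}

\section{Preparatory Steps}

In this section Assumption \ref{AssuPath} holds, $\rho\in\cU$, and $\beta$ is a smooth action of $\Lambda$ with
$$\beta(s)=E_{p_s}\circ\rho(s),\qquad s\in S.$$
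We set $\|p\|_r=\sup_{s}\|p_s\|_r$ and $\epsilon=\|p\|_N$, and suppose that $\epsilon$ is small. All constants are independent of $\rho$ and $\beta$. Conjugation by $E_h$ replaces $p_s$, to first order, by $p_s+\rho(s)\cdot h-h$. The mean of $p_s$ can be absorbed into the model, so the equation to be solved approximately is
\begin{equation}\label{EqLin}
p_s^0+\rho(s)\cdot h-h=0,\qquad s\in S.
\end{equation}

\subsection{Construction of the conjugacy}
Extend $p$ to words by
$$p(s)=p_s,\quad p(s^{-1})=-\rho(s)^{-1}\cdot p_s,\quad p(ww')=p(w)+\rho(w)\cdot p(w'),$$
and let $c(w)=p(w)^0$. Although $\rho$ need not be a homomorphism, $c$ almost descends to $\Lambda$.

\begin{lemma}\label{LemCocycle}
There is $K>1$ such that $\|c(w)-c(w')\|_0\le K^n\epsilon^2$ whenever $w\equiv w'$ and $|w|,|w'|\le n$.
\end{lemma}

\begin{proof}
For a letter $l$ we have $\beta(l)=E_{P(l)}\rho(l)$, with $\|P(l)-p(l)\|_0\ll\epsilon^2$ and $\|p(l)\|_1\ll\epsilon$. If $\beta(w)=E_{P(w)}\rho(w)$ with $P(w)$ small, then $\beta(lw)=E_{P(l)}E_{\rho(l)\cdot P(w)}\rho(lw)$. By \eqref{EqBCH} this equals $E_{P(lw)}\rho(lw)$, where
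$$P(lw)=p(l)+\rho(l)\cdot P(w)+O(\epsilon^2+\epsilon\|P(w)\|_0).$$
By induction there is $K_1>1$ such that
\begin{equation}\label{EqP}
\|P(w)\|_0\le K_1^n\epsilon,\qquad\|P(w)-p(w)\|_0\le K_1^n\epsilon^2
\end{equation}
for $|w|\le n$, as long as $K_1^{n+1}\epsilon\le1$. We may also assume that $\|c(w)\|_0\le K_1^n\epsilon$ for every $n$ and every $|w|\le n$.

Suppose $w\equiv1$ and $K_1^{n+1}\epsilon\le1$. Then $\rho(w)E_{P(w)}$ is the identity of $M$, so
$$y^{-1}\rho(w)\exp\big(P(w)(y\Gamma)\big)y\in\Gamma\qquad\text{for all }y\in G.$$
By connectedness this is a constant $\gamma$. Replacing $y$ by $y\gamma'$ shows that $\gamma$ commutes with every $\gamma'\in\Gamma$. By the Borel density theorem $\gamma$ is central in $G$. Hence $\exp P(w)=\rho(w)^{-1}\gamma$, and $P(w)$ is constant. Now \eqref{EqP} gives $\|c(w)\|_0\le2K_1^n\epsilon^2$. If instead $K_1^{n+1}\epsilon>1$, then $\|c(w)\|_0\le K_1^n\epsilon\le K_1^{2n+1}\epsilon^2$.

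In general $c(w')-c(w)=\rho(w)\cdot c(w^{-1}w')$, and we apply these bounds to $w^{-1}w'$.
\end{proof}

Write $A=\rho(a)$ and $q=p_a^0$. By \eqref{EqMix} and Assumption \ref{AssuPath}(1), the series
$$u^+=\sum_{j\ge0}A^j\cdot q,\qquad u^-=-\sum_{j\ge1}A^{-j}\cdot q$$
converge in $H^{-N}$. Their partial sums are $c(a^{\pm n})$, and
\begin{equation}\label{EqTail}
|u^\pm|_{-N}\ll\epsilon,\qquad|u^\pm-c(a^{\pm n})|_{-N}\ll e^{-\delta n}\epsilon .
\end{equation}

\begin{lemma}\label{LemMatch}
There is $\theta\in(0,1)$ such that for all $s\in S$,
$$|u^+-u^-|_{-N}+|p_s^0+\rho(s)\cdot u^+-u^+|_{-N}\ll\epsilon^{1+\theta}.$$
\end{lemma}

\begin{proof}
Take $n,z,w_i,t_i$ as in Assumption \ref{AssuPath}(2). By Lemma \ref{LemCocycle},
$$\|c(w_{i+1})-c(w_i)-\rho(w_i)\cdot c(t_i)\|_0\le K^{C_0(n+1)}\epsilon^2 .$$
Moreover $c(t_i)$ has mean zero and $|c(t_i)|_N\ll\epsilon$. Summing over $i$ and using \eqref{EqMix}, we find a constant $C_1>0$ with
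$$|c(z)-c(a^n)|_{-N}\ll e^{-\delta n}\epsilon+e^{C_1n}\epsilon^2 .$$
Apply this to $z=a^{-n}$ and to $z=sa^n$, noting that $c(sa^n)=p_s^0+\rho(s)\cdot c(a^n)$. By \eqref{EqTail}, both quantities in the lemma obey the same bound. We may assume $\epsilon>0$. Take $n=\lceil\log(1/\epsilon)/(C_1+\delta)\rceil$ and $\theta=\delta/(C_1+\delta)$.
\end{proof}

\subsection{Smoothing}
The distribution $u^+$ almost solves \eqref{EqLin}. Because it is close to $u^-$, it is also close to a regular function.

\begin{lemma}\label{LemSplit}
For every positive multiple $l$ of $4$ we can write $u^+=u'+u''$, with
$$|u'|_{l-N}\ll_l\|p\|_{l+N},\qquad|u''|_{-N}\ll_l\epsilon^{1+\theta}.$$
\end{lemma}

\begin{proof}
Let $\eta=\delta/2l$. As $\rho$ varies in $\cU$, the element $A$ stays in a compact subset of $G$. Cover this subset by finitely many compact sets, on each of which the spectrum of $\Ad A$ misses a fixed circle $|\zeta|=e^t$ with $|t|<\eta$. We work on one of these sets. Let $P_+$ and $P_-$ be the spectral projections of $\Ad A$ for the outside and the inside of the circle. They are continuous in $A$, and the Cauchy integral formula gives
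$$\|\Ad(A)^{\mp j}P_\pm\|\ll_le^{\eta j},\qquad j\ge0 .$$

Put $L_\pm=\sum_i(P_\pm Y_i)^l$. By \eqref{EqComm} and \eqref{EqMix},
$$|L_\pm(A^{\pm j}\cdot q)|_{-N}\ll_le^{-\delta j}e^{l\eta j}|q|_{l+N}.$$
Summing over $j$ gives $|L_\pm u^\pm|_{-N}\ll_l\|p\|_{l+N}$.

The vectors $P_\pm Y_i$ together span $\fg$, and $4\mid l$. Therefore $L=1+L_++L_-$ is elliptic of order $l$, symmetric, and at least $1$. So it is an isomorphism $H^{l'+l}\to H^{l'}$ for every $l'$. It depends continuously on $A$, so the norm of its inverse is bounded on our compact set. Set
$$u'=L^{-1}(u^++L_+u^++L_-u^-),\qquad u''=L^{-1}L_-(u^+-u^-).$$
Then $u'+u''=u^+$, and $u'$ satisfies the required bound. Since $L^{-1}L_-$ is bounded on $H^{-N}$, the bound for $u''$ follows from Lemma \ref{LemMatch}.
\end{proof}

The decomposition depends on $l$, but our approximate solution will not. For $T\ge1$ define
$$h=S_Tu^+,\qquad B_r=T^{-r}(1+\|p\|_r)+\epsilon^{1+\theta}.$$

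\begin{corollary}\label{CorH}
For $r\ge0$ we have $\|h\|_r\ll_rT^{r+N+m}\epsilon$. For $r\ge N+4$ and $s\in S$,
$$|p_s^0+\rho(s)\cdot h-h|_{-N}\ll_rT^{N+3}B_r,\qquad\|h\|_r\ll_rT^{r+2N+m+3}B_r .$$
\end{corollary}

\begin{proof}
The first bound follows from \eqref{EqSmooth} and \eqref{EqTail}. Apply Lemma \ref{LemSplit} with $r-N-3\le l\le r-N$. By \eqref{EqSmooth},
\begin{align*}
|u^+-h|_{-N}&\ll_rT^{-l}\|p\|_r+\epsilon^{1+\theta},\\
|h|_{r+m}&\ll_rT^{r+m+N-l}\|p\|_r+T^{r+m+N}\epsilon^{1+\theta}.
\end{align*}
Together with Lemma \ref{LemMatch}, these give the other two bounds.
\end{proof}

\subsection{Inductive lemma}
Let $k=4N+3m+2$.

\begin{lemma}\label{LemInductive}
There is $c_0>0$ with the following property. If $T^k\epsilon\le c_0$, then $E_h$ is a diffeomorphism and
$$E_h^{-1}\beta(s)E_h=E_{p'_s}\circ\rho'(s),\qquad s\in S,$$
where the model $\rho'$ is at distance $O(\epsilon)$ from $\rho$, and for all $r\ge k$,
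$$\|p'\|_N\ll_rT^kB_r,\qquad1+\|p'\|_r\ll_rT^{r+k}B_r .$$
\end{lemma}

\begin{proof}
By Corollary \ref{CorH}, $\|h\|_1\ll T^{1+N+m}\epsilon$ is small. Let $\bar p_s=\int p_s$ and $\rho'(s)=\exp(\bar p_s)\rho(s)$. Then
$$E_{p'_s}=E_h^{-1}E_{p_s}E_{\rho(s)\cdot h}E_{-\bar p_s}.$$
Put $k_1=2N+2m+2$. By Lemma \ref{LemComp}, $p'_s$ differs from $p_s^0+\rho(s)\cdot h-h$ by $O(T^{k_1}\epsilon^2)$ in $C^0$. The same lemma and Corollary \ref{CorH} therefore give
$$|p'_s|_{-N}\ll_rT^{k_1}B_r,\qquad1+\|p'_s\|_r\ll_r1+\|p\|_r+\|h\|_r\ll_rT^{r+k_1}B_r .$$
Finally, by \eqref{EqSmooth},
$$\|p'_s\|_N\ll|p'_s|_{N+m}\le T^{2N+m}|p'_s|_{-N}+T^{N+m-r}|p'_s|_r\ll_rT^kB_r.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{ThmKAM}}

Let $y_0=4(k+2)/\theta$ and fix an integer $r_0\ge2y_0$. Let $T_0$ be large and $T_{j+1}=T_j^{1+\theta/2}$. Starting from $\beta_0=\beta$ and the model $\rho_0$, we apply Lemma \ref{LemInductive} with $T=T_j$ at step $j$. This produces $h_j$, the action $\beta_{j+1}=E_{h_j}^{-1}\beta_jE_{h_j}$, a model $\rho_{j+1}$ and an error $p_{j+1}$. Write
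$$\epsilon_j=\|p_j\|_N,\qquad b_{j,r}=T_j^{-r}(1+\|p_j\|_r),\qquad B_{j,r}=b_{j,r}+\epsilon_j^{1+\theta}.$$
Whenever step $j$ is allowed, we have for all $r\ge k$
\begin{equation}\label{EqRec}
\epsilon_{j+1}\ll_rT_j^kB_{j,r},\qquad b_{j+1,r}\ll_rT_j^{k-r\theta/2}B_{j,r}.
\end{equation}
By the choice of $y_0$,
\begin{equation}\label{EqGain}
T_j^{2k-y(1+\theta)}\le T_j^{-4}T_{j+1}^{-y}\qquad\text{for all }y\ge y_0 .
\end{equation}

\begin{lemma}
If $T_0$ is large and $\beta$ is sufficiently $C^{r_0}$-close to $\alpha$, then every step is allowed and $B_{j,r_0}\le T_j^{-y_0}$ for all $j$.
\end{lemma}

\begin{proof}
The bound holds for $j=0$ if $\|p_0\|_{r_0}$ is small in terms of $T_0$. Suppose it holds up to $j$. Then $\epsilon_i\le T_i^{-y_0/2}\le T_i^{-k-1}$ for $i\le j$. Hence $T_j^k\epsilon_j\le c_0$, and $\rho_j$ is at distance $O(\sum_iT_i^{-1})$ from $\rho_0$, so $\rho_j\in\cU$. Thus step $j$ is allowed. By \eqref{EqRec} and \eqref{EqGain},
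$$B_{j+1,r_0}\ll T_j^{2k-y_0(1+\theta)}\le T_j^{-4}T_{j+1}^{-y_0},$$
and $T_j^{-4}$ absorbs the implied constant.
\end{proof}

\begin{lemma}
For every $y>0$, $\epsilon_j=O(T_j^{-y})$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $\beta$ and $y$. Suppose that $\epsilon_j^{1+\theta}=O(T_j^{-y})$ for some $y\ge y_0$, as we know for $y=y_0$. Take an integer $r\ge2y$ and put $x_j=T_j^yb_{j,r}$, which is finite because $\beta_j$ is smooth. By \eqref{EqRec},
$$x_{j+1}\ll_rT_j^{k-y\theta/2}(x_j+O(1)).$$
The exponent is negative, so $x_j$ is bounded and $B_{j,r}=O(T_j^{-y})$. Then \eqref{EqRec} and \eqref{EqGain} give
$$\epsilon_{j+1}^{1+\theta}=O(T_j^{-4}T_{j+1}^{-y})=O(T_{j+1}^{-y-2}).$$
So $y$ can be increased by $2$ any number of times.
\end{proof}

By Corollary \ref{CorH}, $\sum_j\|h_j\|_r<\infty$ for every $r$. Also $\sum_j\|h_j\|_1\ll\sum_jT_j^{-1}$, which is as small as we wish. Therefore $E_{h_0}\circ\dots\circ E_{h_j}$ converges in $C^\infty$ to a diffeomorphism $H$ which is $C^1$-close to the identity. The models converge to a model $\rho_\infty\in\cU$, and $H^{-1}\beta(s)H$ is the translation by $\rho_\infty(s)$ for each $s\in S$. Since $S$ generates $\Lambda$, the theorem follows.\qed

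\section{Proof of Theorem \ref{ThmMain}}

The assertion about division algebras is Lemma \ref{LemMixing}(2). In this section $\phi(g)=\|\Ad g\|^{1-\omega}$ with $\omega>2$.

\begin{proof}[Proof of part (1)]
The group is generated by $a$ and $u_t$, with $au_ta^{-1}=u_{\lambda t}$, and $\rho_0(a)=A$, $\rho_0(u_t)=\exp(tv)$. Replacing $a$ by its inverse if necessary, we assume $\nu=|\lambda|<1$. Take $S=\{a\}\cup\{u_t:|t|\le1\}$. Fix $\eta\in(0,1)$ with $b=(1-\eta)(\omega-1)>1$.

We claim that for all models $\rho$ near $\rho_0$, Assumption \ref{AssuPath}(1) holds and
\begin{equation}\label{EqSyll}
\phi\big(\rho(a^{-i}u_ta^l)\big)\ll\nu^{b(i+l)}\qquad(i,l\ge0),
\end{equation}
provided that $|t|\le1$, and that $|t|\ge\nu$ if $i>0$.

Let $P$ and $Q$ be the projections onto the generalized eigenspaces of $\Ad A$ for $\lambda$ and $\lambda^{-1}$. The map $\ad v$ sends the generalized eigenspace for $\zeta$ into that for $\lambda\zeta$. Hence it is nilpotent, and
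$$P\Ad(\exp tv)Q=\tfrac12t^2P(\ad v)^2Q=\tfrac12t^2P(\ad v)^2 .$$
By the Jacobson--Morozov theorem $v$ lies in the image of $(\ad v)^2$. So this operator is non-zero for $t\ne0$, and in particular $Q\ne0$.

For $\rho$ near $\rho_0$, let $X=\Ad\rho(a)$, and let $P_\rho,Q_\rho$ be its spectral projections for fixed small discs about $\lambda,\lambda^{-1}$. They are close to $P,Q$. Uniformly in $\rho$ and in $\nu\le|t|\le1$, we have
$$\|X^iP_\rho\|\ll\nu^{(1-\eta)i},\quad\|X^{-l}Q_\rho\|\ll\nu^{(1-\eta)l},\quad\|P_\rho\Ad\rho(u_t)Q_\rho\|\gg1 .$$
Since $P_\rho,Q_\rho\neq0$, the first two bounds give $\|X^{\pm l}\|\gg\nu^{-(1-\eta)l}$. This proves Assumption \ref{AssuPath}(1) and the case $i=0$ of \eqref{EqSyll}. The case $i>0$ follows from all three bounds and the identity
$$P_\rho\Ad\rho(u_t)Q_\rho=(X^iP_\rho)\,\Ad\rho(a^{-i}u_ta^l)\,(X^{-l}Q_\rho).$$

We now build the paths. For $z=a\,a^n$ one step suffices. For the other targets, note that $a^{-i}u_ta^{n+i}$ and $a^{-i}u_{t'}a^{n+i}$ differ on the right by an element of $S$ when $|t-t'|\le\nu^{n+i}$. So $t$ can be moved across any interval allowed in \eqref{EqSyll} in $O(\nu^{-n-i})$ steps. The contribution of these steps to $\sum\phi$ is
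\begin{equation}\label{EqStage}
O\big(\nu^{-n-i}\nu^{b(n+2i)}\big)=O\big(\nu^{(b-1)(n+i)}\big).
\end{equation}
With $i=0$, this joins $a^n$ to $u_ta^n$ for any $|t|\le1$.

To reach $a^{-n}$, first go to $u_1a^n$. Let $e_i=(\operatorname{sgn}\lambda)^i$. For $i=1,\dots,n$ in turn, use the relation
$$a^{-(i-1)}u_{e_{i-1}}a^{n+i-1}\equiv a^{-i}u_{\nu e_i}a^{n+i}$$
and then move $t$ from $\nu e_i$ to $e_i$. We arrive at $a^{-n}u_{e_n}a^{2n}$. Next pass through $a^{-n}u_{e_n}a^l$ for $l=2n,\dots,0$, and take one more step to $a^{-n}$. By \eqref{EqSyll} and \eqref{EqStage}, the sum of $\phi$ along the whole path is $O(\nu^{(b-1)n})$. There are $O(\nu^{-2n})$ words, each of length $O(n)$. So Assumption \ref{AssuPath} holds, and Theorem \ref{ThmKAM} applies.
\end{proof}

\begin{proof}[Proof of part (2)]
Let $\mathfrak l$ be the Lie algebra of the subgroup $\Lambda$. A connected Lie group has polynomial growth if all the operators $\ad Y$ on its Lie algebra have purely imaginary spectrum \cite{Gui73}. So for some $Y\in\mathfrak l$, the operator $\ad Y|_{\mathfrak l}$ has an eigenvalue with non-zero real part. Rescale $Y$ so that the imaginary part lies in $2\pi\bZ$, and put $A=\exp Y$. Then $\Ad A$ has an eigenvector $v\in\mathfrak l$ with eigenvalue $\lambda>0$, $\lambda\ne1$.

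Restrict a perturbation $\beta$ to the group generated by $(A,v)$. By part (1) and Theorem \ref{ThmKAM}, we may assume after conjugation that $\beta(A)$ is the translation by an element $A'$ with $\phi(A'^j)\ll e^{-\delta|j|}$.

For $Z\in\mathfrak l$, let $f_Z:M\to\fg$ be the vector field generating $\beta(\exp tZ)$. It is linear in $Z$, and $f_Z=A'^j\cdot f_{\Ad(A)^{-j}Z}$ for all $j\in\bZ$. By \eqref{EqMix},
$$|f_Z^0|_{-N}\ll_\beta e^{-\delta|j|}\,|\Ad(A)^{-j}Z| .$$
The space $\mathfrak l$ is spanned by vectors $Z$ for which $|\Ad(A)^{-j}Z|$ grows at most polynomially, either as $j\to+\infty$ or as $j\to-\infty$. Hence $f_Z^0=0$ for all $Z$. Every $f_Z$ is constant, so $\beta$ is an action by translations.
\end{proof}

\section{Proof of Theorems \ref{ThmSL2}, \ref{ThmEnds} and \ref{ThmHitchin}}

We first show that estimates for $\rho_0$ pass to nearby models, by the usual cone argument.

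\begin{lemma}\label{LemStable}
Let $\cW$ be a set of words which is closed under taking subwords, and suppose $(\sigma_2/\sigma_1)(\pi\rho_0(w))\le Ce^{-\mu|w|}$ on $\cW$ for some $C,\mu>0$. There is $C_2$ with the following property. For every large $L$ there is a neighborhood $\cU$ of $\rho_0$ such that
$$\phi(\rho(w))\ll_L\prod_{i=1}^jC_2\,\phi(\rho_0(v_i))$$
whenever $\rho\in\cU$ and $w=v_1\cdots v_jv'\in\cW$, with $|v_i|=L$ and $|v'|<L$.
\end{lemma}

\begin{proof}
The word $v'$ changes $\phi$ by a factor bounded in terms of $L$, so we discard it. Let $g_i=\pi\rho(v_i)$, let $x_i$ be a unit vector with $|g_ix_i|=\|g_i\|$, and put $y_i=g_ix_i/\|g_i\|$. For $\rho=\rho_0$, the uniform singular value gap on all subwords implies, by \cite[Lemma 2.5]{BPS19}, that $|\langle y_{i+1},x_i\rangle|\ge3c$ for all large $L$. Here $c>0$ is independent of $L$ and $w$.

Fix $L$ so large that also $Ce^{-\mu L}\le c^2/2$. By uniform continuity, all $\rho$ in a small neighborhood of $\rho_0$ satisfy
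$$|\langle y_{i+1},x_i\rangle|\ge2c,\qquad\sigma_2(g_i)\le c^2\|g_i\|,\qquad\phi(\rho(v_i))\le2\phi(\rho_0(v_i)).$$
Suppose $z\ne0$ and $|\langle z,x_{i+1}\rangle|\ge c|z|$. Then $z'=g_{i+1}z$ has norm at least $c\|g_{i+1}\||z|$ and makes an angle at most $c$ with $\bR y_{i+1}$. So $|\langle z',x_i\rangle|\ge c|z'|$. Starting from $z=x_j$, we get $\|g_1\cdots g_j\|\ge c^j\prod\|g_i\|$. Since $\|\Ad g\|$ is submultiplicative, we can take $C_2=2c^{-\omega}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSL2}]
Let $o=i$ in the upper half plane, and put $D(g)=\dist(o,go)=2\log\|g\|$ for $g\in\SL_2(\bR)$. Let $\kappa$ be the number of positive weights of $\tau$, counted with multiplicity. Their sum is $W=\sum\lfloor d_i^2/4\rfloor$. We use Lemma \ref{LemMixing}(1) with $\pi=\pi_\kappa$. By \eqref{EqPi},
$$\frac{\sigma_2}{\sigma_1}(\pi\tau(g))\ll e^{-D(g)/2},\qquad\phi(\tau(g))\ll e^{-bD(g)},$$
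where $b=\omega W-d_1+1$. By \eqref{EqLarge} we can choose $\omega<1/2$ with $b>1$.

We next choose a subset $\Sigma\subset\Lambda$ and an element $a$. If $\Lambda$ is closed and cocompact, let $\Sigma=\Lambda$ and let $a$ be a hyperbolic element. If $\Lambda=BS(1,\lambda)$, let
$$\Sigma=\{x\mapsto\lambda^jx+t:\ j\in\bZ,\ t\in\lambda^j\bZ\},\qquad a(x)=x/\lambda .$$
In both cases $\Sigma o$ is $D_0$-dense in the plane for some $D_0$. The set $\Sigma$ contains all powers of $a$, and for each $s\in\Lambda$ it contains $sa^n$ for all large $n$. For every $R$, the set
$$S=\{\gamma^{-1}\gamma':\ \gamma,\gamma'\in\Sigma,\ \dist(\gamma o,\gamma'o)\le R\}$$
is compact, and it is finite in the second case. Fix $R\ge2D_0+1$ so large that $S$ contains $a$, and also $x\mapsto x+1$ in the second case.

Given $\gamma,\gamma'\in\Sigma$, mark points at unit spacing on the geodesic from $\gamma o$ to $\gamma'o$, and replace them by nearby points of $\Sigma o$. This expresses $\gamma^{-1}\gamma'$ as a word of length $D(\gamma^{-1}\gamma')+O(1)$, each of whose subwords $v$ satisfies $D(v)\ge|v|-2D_0-1$. In particular $S$ generates $\Lambda$. Apply Lemma \ref{LemStable} to the set consisting of these words, their subwords and the powers of $a$. Fix $b'\in(1,b)$ and take $L$ large. For $\rho$ near $\rho_0$ we obtain Assumption \ref{AssuPath}(1), and $\phi(\rho(w))\ll e^{-b'|w|}$ for the words just constructed.

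Let $R_n=D(a^n)\asymp n$. The points $a^no$ and $zo$ lie within bounded distance of the circle of radius $R_n$ about $o$, which has length $O(e^{R_n})$. Following this circle, we join $a^n$ to $z$ by $O(e^{R_n})$ elements $\gamma_i\in\Sigma$, with $D(\gamma_i)=R_n+O(1)$ and $D(\gamma_i^{-1}\gamma_{i+1})=O(1)$. Represent $\gamma_i$ and $\gamma_i^{-1}\gamma_{i+1}$ by words $w_i$ and $t_i$ as above. Then $\sum\phi(\rho(w_i))\ll e^{(1-b')R_n}$. This is Assumption \ref{AssuPath}(2), and local rigidity follows.

Now let $\tau$ be irreducible. Let $A$ and $\exp v$ be the images of $x\mapsto\lambda x$ and $x\mapsto x+1$, so that $v$ is a regular nilpotent matrix. The perturbed action is conjugate to the one generated by a nearby pair $A'$, $\exp v'$, with $\Ad(A')v'=\lambda v'$. For $BS(1,\lambda)$ this identity is the logarithm of the defining relation. The relation holds modulo the finite center, and hence exactly, by closeness.

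It follows that $v'$ is nilpotent. If $e$ is a cyclic vector for $v$, the matrix sending $v^ie$ to $v'^ie$, $0\le i<d$, is close to the identity and conjugates $v$ to $v'$. So we may assume $v'=v$. Then $A'A^{-1}$ commutes with $v$ and is close to the identity, so it equals $\exp(\sum_{i\ge1}c_iv^i)$. With $Z=\sum c_i(1-\lambda^i)^{-1}v^i$, conjugation by $\exp Z$ fixes $v$ and takes $A$ to $A'$.
\end{proof}

For hyperbolic groups the paths come from the connectedness of annuli in finitely presented groups. This is known (see \cite{Gou14}), and we include the short proof.

\begin{lemma}\label{LemAnnulus}
Let $\Lambda$ have a finite presentation with relators of length at most $\ell$, and let $R'\ge R+\ell$. If two points $x,y$ of $\mathcal A=\{R\le|\gamma|\le R'\}$ are joined in the Cayley graph by a path in $\{|\gamma|\ge R\}$, then they are joined by a path in $\mathcal A$.
\end{lemma}

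\begin{proof}
Let $\chi$ be the indicator function of the component of $x$ in $\mathcal A$. For an oriented edge $(\gamma,\gamma')$, put $\zeta=\chi(\gamma')-\chi(\gamma)$ if $|\gamma|,|\gamma'|\le R'$, and $\zeta=0$ otherwise. Then $\zeta$ vanishes on all edges in $\{|\gamma|\ge R\}$, and it is exact on the ball $\{|\gamma|\le R'\}$. Each relator loop lies in one of these two sets. So the sum of $\zeta$ over any loop is zero. Its sum along the given path is $0$, and its sum along a path from $x$ to $y$ inside the ball is $\chi(y)-1$. Hence $\chi(y)=1$.
\end{proof}

\begin{corollary}\label{CorHyp}
Let $\Lambda$ be a one-ended hyperbolic group. If $\pi\circ\rho_0$ is $1$-Anosov and $\sum_{\gamma\in\Lambda}\phi(\rho_0(\gamma))<\infty$, then $\alpha$ is locally rigid.
\end{corollary}

\begin{proof}
Take a finite generating set $S$ containing an element $a$ of infinite order. Then $|a^j|\ge c|j|$ in $\Lambda$, for some $c\in(0,1]$. Represent each $\gamma$ by its lexicographically first geodesic word $w_\gamma$. This family is closed under taking subwords. Apply Lemma \ref{LemStable} to its union with the powers of $a$. Since the series converges, we can choose $L$ with
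$$C_2\sum_{|\gamma|=L}\phi(\rho_0(\gamma))\le\tfrac12,\qquad C_2\,\phi(\rho_0(a^{\pm L}))\le\tfrac12 .$$
For $\rho$ near $\rho_0$, this gives Assumption \ref{AssuPath}(1) and
\begin{equation}\label{EqSphere}
\sum_{|\gamma|=l}\phi(\rho(w_\gamma))\ll2^{-l/L}\qquad(l\ge0).
\end{equation}

Let $R=cn-1$. The rays $a^j$, $a^{-j}$ and $sa^j$, $j\ge n$, go to infinity inside $\{|\gamma|\ge R\}$. Since $\Lambda$ is one-ended, they lie in the same component of this set. By Lemma \ref{LemAnnulus}, $a^n$ and $z$ are joined by a simple path in $\{R\le|\gamma|\le n+1+\ell\}$. It has $e^{O(n)}$ vertices. By \eqref{EqSphere}, the sum of $\phi(\rho(w_\gamma))$ along it is $O(2^{-cn/L})$. So Theorem \ref{ThmKAM} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEnds}]
Passing to inverses shows that a $\kappa$-Anosov representation into $\SL_n(\bR)$ is also $(n-\kappa)$-Anosov. So we may assume $\kappa\le n/2$. Use Lemma \ref{LemMixing}(1) for $\SL_{nj}(\bR)$, with $\pi=\pi_{\kappa j}$ and $\omega=1/3$. By \eqref{EqPi}, $\pi\circ\rho_0^{\oplus j}$ is $1$-Anosov, and for $j>3$,
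$$\phi(\rho_0^{\oplus j}(\gamma))\ll\Big(\frac{\sigma_1}{\sigma_n}(\rho_0(\gamma))\Big)^{1-j/3}\ll e^{-\mu(j/3-1)|\gamma|}.$$
This is summable for all $j$ beyond a threshold which is independent of $\Gamma$. If $\Lambda$ is one-ended, Corollary \ref{CorHyp} gives local rigidity.

Otherwise, by Stallings' theorem \cite{Sta68}, $\Lambda=\Lambda_1*\Lambda_2$ with both factors infinite. Their images are unbounded, so both act ergodically by Moore's theorem. Choose a diffeomorphism $F$, arbitrarily $C^\infty$-close to the identity, which does not preserve Haar measure. Let $\beta=\alpha$ on $\Lambda_1$ and $\beta=F\alpha F^{-1}$ on $\Lambda_2$. By ergodicity, a $\beta$-invariant smooth probability measure would equal both Haar measure and its image under $F$. So there is none, and $\beta$ is not smoothly conjugate to an action by translations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHitchin}]
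A Hitchin representation $\rho_0$ is $1$-Anosov \cite{Lab06}, and hence so is $\Ad\circ\rho_0$. Normalize the symmetric space of $\SL_d(\bR)$ so that the plane of the irreducible $\SL_2(\bR)$ has curvature $-1$. Potrie and Sambarino \cite[Theorem A]{PS17} proved that the critical exponent of $\rho_0$ for this metric is at most $1$. An element $g$ moves the base point by
$$\Big(\frac{12}{d^3-d}\sum_i(\log\sigma_i(g))^2\Big)^{1/2}\le\log\frac{\sigma_1(g)}{\sigma_d(g)} .$$
Since $\omega-1>1$, the series $\sum_\gamma\|\Ad\rho_0(\gamma)\|^{1-\omega}$ converges. The surface group is one-ended, so Corollary \ref{CorHyp} applies with $\pi=\Ad$.
\end{proof}

\begin{thebibliography}{CHH88}
\bibitem[Asa12]{Asa12} M. Asaoka, \emph{Nonhomogeneous locally free actions of the affine group}, Ann. of Math. 175 (2012).
\bibitem[Asa15]{Asa15} M. Asaoka, \emph{Local rigidity of homogeneous actions of parabolic subgroups of rank-one Lie groups}, J. Mod. Dyn. 9 (2015).
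\bibitem[Bad08]{Bad08} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).
\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BW04]{BW04} L. Burslem and A. Wilkinson, \emph{Global rigidity of solvable group actions on $S^1$}, Geom. Topol. 8 (2004).
\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[DK10]{DK10} D. Damjanovi\'c and A. Katok, \emph{Local rigidity of partially hyperbolic actions I. KAM method and $\bZ^k$ actions on the torus}, Ann. of Math. 172 (2010).
\bibitem[FKS13]{FKS13} D. Fisher, B. Kalinin and R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, J. Amer. Math. Soc. 26 (2013).
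\bibitem[FM09]{FM09} D. Fisher and G. Margulis, \emph{Local rigidity of affine actions of higher rank groups and lattices}, Ann. of Math. 170 (2009).
\bibitem[Ghy85]{Ghy85} \'E. Ghys, \emph{Actions localement libres du groupe affine}, Invent. Math. 82 (1985).
\bibitem[Ghy93]{Ghy93} \'E. Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993).
\bibitem[Gou14]{Gou14} A. Gournay, \emph{A remark on the connectedness of spheres in Cayley graphs}, C. R. Math. Acad. Sci. Paris 352 (2014).
\bibitem[Gui73]{Gui73} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).
\bibitem[Ham82]{Ham82} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).
\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
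\bibitem[KS94]{KS94} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994).
\bibitem[KS97]{KS97} A. Katok and R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997).
\bibitem[Kna86]{Kna86} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.
\bibitem[Lab06]{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem[Liu19]{Liu19} Q. Liu, \emph{Local rigidity of certain solvable group actions on tori}, arXiv:1910.13541.
\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Oh02]{Oh02} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
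\bibitem[PS17]{PS17} R. Potrie and A. Sambarino, \emph{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. 209 (2017).
\bibitem[SY21]{SY21} R. Spatzier and L. Yang, \emph{Exponential mixing, KAM and smooth local rigidity}, arXiv:2106.01585.
\bibitem[Sta68]{Sta68} J. Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. 88 (1968).
\bibitem[VW19]{VW19} K. Vinhage and Z. J. Wang, \emph{Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method}, Geom. Dedicata 200 (2019).
\bibitem[Vog86]{Vog86} D. Vogan, \emph{The unitary dual of $\GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).
\bibitem[Wan19]{Wan19} Z. J. Wang, \emph{Local rigidity of weak or no hyperbolicity algebraic actions}, arXiv:1908.10496.
\bibitem[WX20]{WX20} A. Wilkinson and J. Xue, \emph{Rigidity of some abelian-by-cyclic solvable group actions on $\mathbb T^N$}, Comm. Math. Phys. 376 (2020).
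\end{thebibliography}

\end{document}
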